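\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{thmIntro}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{que}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\renewcommand\labelenumi{(\roman{enumi})}
\newcommand{\eps}{\varepsilon}
\newcommand{\X}{\mathcal X}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}

\title{Fixed point properties for uniformly convex Busemann spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct an infinite finitely generated group that fixes a point whenever it acts by isometries on a complete uniformly convex Busemann space. This class contains all complete CAT(0) spaces and all uniformly convex Banach spaces. No condition is imposed on the dimension, the singularities or the spectral gaps of the space. For each modulus of convexity, we obtain a non-elementary torsion-free hyperbolic group with the fixed point property for all such spaces with that modulus. The groups are random. We show that an action without a fixed point would force a system of identities between midpoints, and that this system cannot be satisfied.
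\end{abstract}

\section{Introduction}

Let $\X$ be a class of metric spaces. A group has \emph{property F$\X$} if each of its isometric actions on a member of $\X$ fixes a point. When the members of $\X$ are complete and uniformly convex, bounded sets have centres, so finite groups have this property. This article asks how large $\X$ can be if an infinite finitely generated group is to have it.

Tessera and Winkel \cite{TW}, extending work of Gromov \cite{Gro}, study property F$\X$ for any class of uniformly convex metric spaces that is closed under rescaled ultraproducts and closed convex subspaces. They show for example that the property passes from a compactly generated locally compact group to a compactly presented cover. Their theory does not say whether, for a given class, there is an infinite discrete group to which it applies. We prove that there is one as soon as the spaces are non-positively curved in the sense of Busemann. All the classes listed in \cite[\S1.2]{TW} are of this kind.

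The rest of the introduction has three parts.
\begin{itemize}
\item \S\ref{in:results} contains the definitions and the results.
\item \S\ref{in:earlier} compares them with earlier fixed point theorems.
\item \S\ref{in:method} describes the proof and the origin of its ingredients.
\end{itemize}

\subsection{Uniformly convex Busemann spaces}\label{in:results}

A \emph{modulus} is a function $\eps\mapsto\delta_\eps$ from $(0,\infty)$ to $(0,1)$.

\begin{definition}\label{def:UCB}
A complete metric space $X$ is a \emph{uniformly convex Busemann space with modulus $\delta$} if each pair $x,y\in X$ has a midpoint $m(x,y)$, in such a way that
\begin{equation}\tag{B}\label{B}
d\big(m(x,y),m(x',y')\big)\le \tfrac12 d(x,x')+\tfrac12 d(y,y')
\end{equation}
and, writing $M=\max(d(z,x),d(z,y))$,
\begin{equation}\tag{UC}\label{UC}
d(x,y)\ge\eps M\quad\Longrightarrow\quad d\big(z,m(x,y)\big)\le(1-\delta_\eps)M .
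\end{equation}
The class of these spaces is denoted by $\X_\delta$.
\end{definition}

If $z\ne z'$ were two midpoints of $x,y$, then \eqref{UC} would put $m(z,z')$ at distance less than $\frac12d(x,y)$ from both $x$ and $y$. So $X$ is uniquely geodesic, and \eqref{UC} is the notion of uniform convexity used in \cite{TW}. Spaces satisfying both conditions are the setting of the superrigidity theorem of Gelander, Karlsson and Margulis \cite{GKM}. They include complete CAT(0) spaces, closed convex subsets of uniformly convex Banach spaces, and spaces of $L^p$-maps into either of these for $1<p<\infty$.

\begin{thmIntro}[See Theorem \ref{thm:main}]\label{thm:A}
For every modulus $\delta$ there is a non-elementary torsion-free hyperbolic group with property F$\X_\delta$. It can be chosen to have a finite two-dimensional classifying space.
\end{thmIntro}

\begin{corollary}[See \S\ref{sec:consequences}]\label{cor:classes}
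Let $\X$ be a class of uniformly convex Busemann spaces that is closed under rescaled ultraproducts. Then some non-elementary hyperbolic group has property F$\X$.
\end{corollary}

Passing to a common quotient removes the dependence on the modulus.

\begin{thmIntro}[See \S\ref{sec:consequences}]\label{thm:B}
There is an infinite finitely generated group $G$ such that every isometric action of $G$ on a uniformly convex Busemann space has a fixed point. One can take $G$ to be acylindrically hyperbolic. Moreover, every countable group embeds in a finitely generated group with this fixed point property.
\end{thmIntro}

\begin{corollary}[See \S\ref{sec:consequences}]\label{cor:affine}
Let $G$ be as in Theorem \ref{thm:B}. Every action of $G$ on a uniformly convex Busemann space by uniformly Lipschitz, midpoint-preserving maps has a fixed point.
\end{corollary}

These statements are sharp in two respects.
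\begin{itemize}
\item The group in Theorem \ref{thm:B} cannot be hyperbolic, since every hyperbolic group acts properly on some $\ell^p$-space with $1<p<\infty$ \cite{Yu}.
\item Uniform convexity cannot be weakened to strict convexity. Every countable group acts properly on a strictly convex reflexive Banach space \cite{BG}, and such a space satisfies \eqref{B}.
\end{itemize}
We do not know whether \eqref{B} can be dropped (see \S\ref{sec:questions}).

\subsection{Earlier fixed point theorems}\label{in:earlier}

For Banach spaces, Lafforgue \cite{Laf} proved that cocompact lattices in $\mathrm{SL}_3(\mathbb Q_p)$ have the fixed point property for all uniformly convex targets. Oppenheim \cite{Opp} and de Laat and de la Salle \cite{dLdlS} treated real groups of higher rank. These proofs use the linear structure, and the lattices concerned act without a fixed point on a building or a symmetric space.

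For non-linear targets, there are infinite finitely generated groups that fix a point in every finite-dimensional contractible space \cite{ABJLMS}; see also \cite{MO,CK}. In infinite dimension, the known fixed point theorems for Gromov's random groups \cite{Gro} need a non-linear spectral gap. Izeki, Kondo and Nayatani \cite{IKN} cover CAT(0) spaces whose tangent cones are not too singular. Naor and Silberman \cite{NS} cover $p$-uniformly convex spaces that admit expanders of logarithmic girth. Such hypotheses are a real restriction, because expanders of logarithmic girth can be embedded in CAT(0) spaces \cite{Kon}. As far as we know, the literature contains no infinite finitely generated group with a fixed point in every complete CAT(0) space.

The closest work is a recent preprint of OpenAI \cite{OAI}, which constructs a hyperbolic group with no geometric action on a proper CAT(0) space. Properness plays a small part there, and the CAT(0) case of Theorem \ref{thm:A} can probably also be extracted from that argument. The argument is specific to CAT(0) geometry. It shows that sharp quadratic inequalities are equalities, and then computes with scalar products in a tangent cone. Neither tool exists in $\X_\delta$.

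\subsection{An affine obstruction}\label{in:method}

We take from \cite{OAI} the scheme for building the groups. Random labelled graphs are imposed as relators in two nested stages, just below the critical density. Independent samples are obtained by gluing copies of a pattern. Hyperbolicity follows from a count with multiplicities, in the tradition of Ollivier \cite{Oll}, together with planar separators. Our relators differ from those of \cite{OAI}, and we prove everything we need about them in \S\ref{sec:groups}.

The new part is the geometry, which has two steps. First, consider an equivariant map that almost minimises the energy. Move each endpoint of a typical edge to an iterated midpoint of nearby points, chosen almost independently of that edge. We show that this cannot shorten the edge on average (Lemma \ref{lem:separated}). Thus many instances of \eqref{B} become equalities, and these produce flat parallelograms. The norms on the parallelograms are unknown and play no role.

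Second, we exhibit a system of parallelograms that cannot exist (\S\ref{sec:rigid}). It concerns three points $p_i$ adjacent to a point $b$, three further points $q_i$, and a point $x$ with $m(x,p_i)=m(x,q_i)$. The parallelograms force $b,p_1,p_2,p_3,x$ to be arranged like a vertex of a parallelepiped, its three neighbours and the opposite vertex. The points $m(x,p_i)$ therefore span a flat triangle. The $q_i$ are forced to be the ends of a tripod of the same size as the triangle $p_1p_2p_3$, and so the points $m(x,q_i)$ are also the ends of a tripod. The two descriptions are compatible only in a degenerate case, which is then ruled out.

\section{Midpoints in uniformly convex Busemann spaces}

Throughout this section $X\in\X_\delta$. Geodesics are parametrised with constant speed, possibly zero. By \eqref{B}, the distance between two geodesics is a convex function of the parameter. In particular balls are convex. The class $\X_\delta$ is closed under rescaling. An ultralimit of pointed spaces in $\X_\delta$ is a uniformly convex Busemann space with modulus $\eps\mapsto\delta_{\eps/2}$, and its midpoints are the limits of midpoints.

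\subsection{Iterated midpoints}

A \emph{midpoint expression} is a formal expression built from variables using $m$. Evaluated in a vector space, an expression $W$ is a convex combination $\sum\theta_ix_i$. Induction on \eqref{B} gives
\begin{equation}\label{eq:W}
d\big(W(x_1,\dots,x_r),W(y_1,\dots,y_r)\big)\le\sum\theta_i\,d(x_i,y_i).
\end{equation}
Let $M_k$ be the balanced expression in $2^k$ variables. So $M_0(x)=x$, and $M_{k+1}$ is the midpoint of the values of $M_k$ on the two halves of its variables.

The following law of large numbers takes the place of Sturm's theorem for CAT(0) spaces \cite{Stu}. For related barycentres in Busemann spaces, see \cite{Nav}.

\begin{lemma}\label{lem:LLN}
Given $\delta$ and $\rho>0$, there is a sequence $\eps_k\to0$ with the following property. Let $X\in\X_\delta$, and let $Z_1,\dots,Z_{2^k}$ be independent random points with the same finitely supported law on a closed ball of radius $\rho$ in $X$. Then some point $y$ of this ball satisfies
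\[\E\, d\big(M_k(Z_1,\dots,Z_{2^k}),y\big)^2\le\eps_k.\]
\end{lemma}

\begin{proof}
Let $o$ be the centre of the ball. For $x,x'$ in the ball put
\[\Delta(x,x')=\tfrac12d(o,x)^2+\tfrac12d(o,x')^2-d(o,m(x,x'))^2 .\]
Write $a=d(o,x)$ and $a'=d(o,x')$, and assume $a\ge a'$. By \eqref{B} we have $\Delta\ge\frac14(a-a')^2\ge0$.

Fix $\eta>0$, and put $\theta=\delta_{\eta/\rho}$ and $\kappa=\theta^2\eta^2/16$. We claim that $d(x,x')\ge\eta$ implies $\Delta\ge\kappa$. Indeed, in this case $a\ge\eta/2$. If $a'\le(1-\theta)a$, then $\Delta\ge\frac14\theta^2a^2\ge\kappa$. Otherwise \eqref{UC} gives $d(o,m(x,x'))\le(1-\theta)a\le a'$, and so $\Delta\ge\frac12(1-(1-\theta)^2)a^2\ge\kappa$.

Let $Y_j,Y_j'$ be independent copies of $M_j(Z_1,\dots,Z_{2^j})$. Then
\[\E\, d(o,Y_j)^2-\E\, d(o,Y_{j+1})^2=\E\,\Delta(Y_j,Y_j')\ge\kappa\,\mathbb P\big(d(Y_j,Y_j')\ge\eta\big).\]
Summing over $j<k$, we find $j<k$ with $\E\, d(Y_j,Y_j')^2\le\eta^2+4\rho^4/(\kappa k)$. By \eqref{B}, the left side is non-increasing in $j$, so the same bound holds for $j=k$. Take for $y$ a suitable value of $Y_k'$, and let $\eps_k$ be the infimum of the bound over $\eta$.
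\end{proof}

\subsection{Affine maps}

A map from a convex subset of $\R^j$ to $X$ is \emph{affine} if it is continuous and preserves midpoints. It then sends segments to geodesics. An affine map on a simplex is determined by its values at the vertices. The next two lemmas are versions of standard facts (compare \cite{Bow,HL}).

\begin{lemma}\label{lem:norm}
Let $C\subseteq\R^j$ be convex with non-empty interior, and let $h\colon C\to X$ be affine. There is a function $\|\cdot\|$ on $\R^j$, with $\|tv\|=|t|\,\|v\|$, such that $d(h(P),h(P'))=\|P-P'\|$ for all $P,P'\in C$.
\end{lemma}

\begin{proof}
For $P$ in the interior of $C$, let $\sigma(P,v)$ be the speed of the geodesic $t\mapsto h(P+tv)$. Given another interior point $P'$, choose $O\in C$ and $\lambda\in(0,1]$ with $P'=O+\lambda(P-O)$. For small $t$, convexity of the distance between geodesics issuing from $h(O)$ gives
\[d\big(h(P'),h(P'+\lambda tv)\big)\le\lambda\, d\big(h(P),h(P+tv)\big).\]
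Thus $\sigma(P',v)\le\sigma(P,v)$. By symmetry, $\|v\|=\sigma(P,v)$ is independent of $P$. This proves the formula in the interior of $C$, and continuity does the rest.
\end{proof}

\begin{lemma}\label{lem:prism}
Let $h_0,h_1\colon C\to X$ be affine, and suppose that $d(h_0(P),h_1(P))=L$ for all $P\in C$. Let $h(P,t)$ be the point with parameter $t$ on the geodesic from $h_0(P)$ to $h_1(P)$. Then $h\colon C\times[0,1]\to X$ is affine.
\end{lemma}

\begin{proof}
Continuity follows from convexity of the distance. Let $(\bar P,\bar t)$ be the midpoint of $(P,t)$ and $(P',t')$, and let $z=m(h(P,t),h(P',t'))$. By \eqref{B} we have $d(z,h_0(\bar P))\le\bar tL$ and $d(z,h_1(\bar P))\le(1-\bar t)L$. Since geodesics are unique, $z=h(\bar P,\bar t)$.
\end{proof}

\begin{definition}
Two ordered pairs of points are \emph{parallel}, written $(y,z)\parallel(y',z')$, if
\[d(y,z)=d(y',z')=d\big(m(y,y'),m(z,z')\big).\]
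\end{definition}

In this case the distance between the geodesics $[y,y']$ and $[z,z']$ is convex and takes the same value at $0$, $\frac12$ and $1$, so it is constant. By Lemma \ref{lem:prism} there is an affine map from a parallelogram to $X$ that sends the corners, in cyclic order, to $y,z,z',y'$. In particular
\begin{equation}\label{eq:diagonals}
(y,z)\parallel(y',z')\quad\Longrightarrow\quad m(y,z')=m(y',z).
\end{equation}

\section{A rigid configuration}\label{sec:rigid}

\subsection{Blocks and tight configurations}

A \emph{block} is a complete bipartite graph with three ordered vertices on one side, called \emph{tips}, and two ordered vertices on the other, called \emph{poles}. Let $\Pi$ be the union of the following seven blocks, where $i$ runs over $\mathbb Z/3=\{1,2,3\}$ and different symbols denote different vertices.
\[
\begin{array}{c|c|c}
\text{block}&\text{tips}&\text{poles}\\\hline
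R_i&x,\ p_i,\ q_i&u_i,\ u_i'\\
Q&q_1,\ q_2,\ q_3&v,\ v'\\
D_i&p_{i+1},\ p_{i+2},\ x_i&b,\ z_i
\end{array}
\]
The graph $\Pi$ is connected and bipartite, and has $39$ edges. We call the tips \emph{even} and the poles \emph{odd}. The three edges $p_ib$ are called \emph{loose}. Each loose edge lies in two of the $D_j$, and every other edge lies in exactly one of the seven blocks. The \emph{frame} $\Theta\subset\Pi$ is the union of $R_1,R_2,R_3,Q$ and the loose edges. It has $27$ edges.

A \emph{configuration} is a map from the vertices of $\Pi$ to a uniformly convex Busemann space $X$. We use the same symbol for a vertex and its image, and put
\[c=m(x,b),\qquad c_i=m(x,p_i),\qquad a_i=m(p_{i+1},p_{i+2}).\]
The \emph{width} $r(\cdot)$ of one of the seven blocks is the distance between its first two tips.

\begin{definition}
A configuration is \emph{tight} if it satisfies the following conditions.
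\begin{itemize}
\item[(T1)] $(y,w)\parallel(w',y')$ whenever $y,y'$ are two different tips and $w,w'$ the two poles of one of the seven blocks.
\item[(T2)] $(p_i,b)\parallel(x,u_j)$ whenever $i\ne j$.
\item[(T3)] $(p_i,b)\parallel(c_i,a_i)$ for each $i$.
\item[(T4)] $d\big(W(b,p_2,p_3),W(p_1,z_3,z_2)\big)=d(b,p_1)$ for every midpoint expression $W$ in three variables.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:first}
Suppose that a configuration satisfies {\rm(T1)} and {\rm(T2)}.
\begin{enumerate}
\item In each block the six edges have the same length. The three pairs of tips have a common midpoint, and the distance between any two tips is the width.
\item The edges of all the $R_i$ and $D_i$ have a common length $L$.
\item We have $d(c,c_i)\le L/2$ and $d(c,a_i)\le L/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By (T1), disjoint edges of a block have the same length, and any two edges are linked by a chain of such pairs. By \eqref{eq:diagonals}, the midpoint of any two tips is the midpoint of the poles. The three tips are therefore equidistant from it.

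(ii) This follows from (i) and the equalities $d(p_i,b)=d(x,u_j)$ for $i\neq j$.

(iii) The first inequality follows from \eqref{B}. By (T2) and \eqref{eq:diagonals} we have $c=m(p_{i+1},u_{i+2})$. Hence $d(c,a_i)\le\frac12d(u_{i+2},p_{i+2})=L/2$.
\end{proof}

\subsection{The obstruction}

\begin{proposition}\label{prop:rigid}
In a tight configuration, $r(D_i)\le r(Q)$ for each $i$. If equality holds for all three indices, then $r(Q)=0$ and $r(R_1)=2L$.
\end{proposition}

\begin{proof}
Let $e_1,e_2,e_3$ be the standard basis of $\R^3$. Let $\Sigma$ be the simplex with vertices $0,e_1,e_2,e_3$, and put $\xi=e_1+e_2+e_3$.

\medskip\noindent\emph{Step 1. There is an affine map $h\colon\Sigma\to X$ with $h(0)=b$ and $h(e_i)=p_i$.}

Let $C$ be the triangle with vertices $0,e_2,e_3$. By (T1) for $D_1$, the points $b,p_2,z_1,p_3$ are the corners of an affine parallelogram. So there is an affine map $h_0\colon C\to X$ sending $0,e_2,e_3$ to $b,p_2,p_3$.

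For a midpoint expression $W$, put $P_W=W(0,e_2,e_3)$ and $y_W=W(p_1,z_3,z_2)$. By (T4) we have $d(h_0(P_W),y_W)=L$. Suppose that $P_W=P_{W'}$. Using also the expression $m(W,W')$, we see that $y_W$, $y_{W'}$ and their midpoint are all at distance $L$ from $h_0(P_W)$. By \eqref{UC}, $y_W=y_{W'}$. Thus $h_1(P_W)=y_W$ defines a midpoint-preserving map on the dyadic points of $C$.

Two dyadic points $P,P'$ are the values of some $M_k$ on two lists of vertices of $C$ that differ in a proportion at most $\|P-P'\|_{\ell^1}$ of their entries. So $h_1$ is Lipschitz by \eqref{eq:W}. It extends to an affine map on $C$ at constant distance $L$ from $h_0$. Lemma \ref{lem:prism} now gives an affine map on the prism $C+[0,1]e_1$, which contains $\Sigma$.

\medskip
For $y\in X$, let $\Phi_t(y)$ be the point with parameter $t$ on the geodesic from $y$ to $x$. The map $\Phi_t$ is $(1-t)$-Lipschitz. Call $P\in\Sigma$ \emph{good} if, for all small $t>0$, the point $(1-t)P+t\xi$ lies in $\Sigma$ and
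\[\Phi_t(h(P))=h\big((1-t)P+t\xi\big).\]

\noindent\emph{Step 2. The point $P=\sigma e_i$ is good for $0\le\sigma<1$.}

Put $\bar e_i=\frac12(e_{i+1}+e_{i+2})$, so that $h(\bar e_i)=a_i$ and $\xi=e_i+2\bar e_i$. By (T3) there is an affine map $g$ on the parallelogram spanned by $e_i$ and $\bar e_i$ with
\[g(0)=b,\quad g(e_i)=p_i,\quad g(\bar e_i)=a_i,\quad g(e_i+\bar e_i)=c_i .\]
It agrees with $h$ on the triangle with vertices $0,e_i,\bar e_i$. Since $d(a_i,c_i)=L$, Lemma \ref{lem:first}(iii) shows that $c=m(a_i,c_i)=g(\frac12e_i+\bar e_i)$ and $d(c,c_i)=L/2$.

The $\frac12$-Lipschitz map $\Phi_{1/2}$ sends $b$ to $c$ and $p_i$ to $c_i$, and $d(b,p_i)=L$. It must therefore send $h(P)$ to the point with parameter $\sigma$ on $[c,c_i]$, which is $g(\frac12(P+\xi))$. Hence $\Phi_t(h(P))=g((1-t)P+t\xi)$ for $t\le\frac12$. As $\sigma<1$, for small $t$ the argument of $g$ lies in the triangle on which $g=h$.

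\medskip\noindent\emph{Step 3. We have}
\begin{equation}\label{eq:homothety}
d(c_i,c_j)=\tfrac12d(p_i,p_j)\qquad\text{\emph{and}}\qquad d\big(c_1,m(c_2,c_3)\big)=\tfrac12d(p_1,a_1).
\end{equation}

Let $P,P'$ be good. By Lemma \ref{lem:norm}, for small $t$ we have
\[d\big(\Phi_t(h(P)),\Phi_t(h(P'))\big)=(1-t)\,d\big(h(P),h(P')\big).\]
The left side is convex in $t$ and vanishes at $t=1$, so the equality holds for all $t\in[0,1]$. Since $\Phi_t$ is $(1-t)$-Lipschitz, it sends the midpoint of $h(P),h(P')$ to the midpoint of their images. In particular $\frac12(P+P')$ is good.

Apply this to the pairs $\sigma e_i,\sigma e_j$, and then to the pair $\sigma e_1,\sigma\bar e_1$. Taking $t=\frac12$ and letting $\sigma\to1$ gives \eqref{eq:homothety}.

\medskip\noindent\emph{Step 4. Conclusion.}

Let $r=r(Q)$, let $o$ be the common midpoint of the pairs $q_i,q_j$, and put $o'=m(x,o)$. Lemma \ref{lem:first}(i) for $R_i$ gives $c_i=m(x,q_i)$. Hence $d(c_i,o')\le\frac12d(q_i,o)=r/4$. By \eqref{eq:homothety} we get $d(p_i,p_j)\le r$, which is the first assertion.

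Suppose that $d(p_i,p_j)=r$ for all $i\ne j$. Then $d(c_2,c_3)=r/2$, so $o'=m(c_2,c_3)$. The second equality in \eqref{eq:homothety} gives $d(p_1,a_1)\le r/2$. Since $d(p_2,a_1)=r/2$ and $d(p_1,p_2)=r$, it follows that $a_1=m(p_1,p_2)=a_3$. On the other hand, Lemma \ref{lem:norm} applied to $h$ gives $d(a_1,a_3)=\frac12d(p_3,p_1)=r/2$. So $r=0$. Then $a_1=p_1$, and by (T3),
\[r(R_1)=d(x,p_1)=2d(c_1,a_1)=2L.\qedhere\]
\end{proof}

\section{The random groups}\label{sec:groups}

\subsection{The model}

Fix $0<\alpha<\frac18$. A \emph{labelling} of a graph is an injective map from its edges to $[n]=\{1,\dots,n\}$. All blocks are identified with one another through the orderings of their tips and poles. We \emph{select} each labelling of the block with probability $n^{-4-\alpha}$, and each labelling of the frame $\Theta$ with probability $n^{-8-\alpha}$, all independently. A selected labelling of $\Theta$ is \emph{complete} if its restrictions to $R_1,R_2,R_3,Q$ are also selected. We speak of \emph{selected blocks} and \emph{complete frames}. An event holds \emph{with high probability} if its probability tends to $1$ as $n\to\infty$, all other parameters being fixed.

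Let $\Xi$ be the graph obtained from $\Theta$ by replacing each of $R_1,R_2,R_3,Q$ with a new vertex joined to its three tips. It is a subdivision of $K_{3,3}$ and has girth $6$. We build a finite $2$-complex $K$ in three stages.
\begin{enumerate}
\item Start with a graph $K_0$ having an even vertex, an odd vertex, and $n$ edges between them indexed by $[n]$. These edges are the \emph{letters}. A labelling of a block, of $\Theta$ or of $\Pi$ defines a parity-preserving map of that graph to $K_0$.
\item For each selected block $\lambda$, attach the cone on the block along this map. Its apex is denoted by $o_\lambda$.
\item A complete frame $T$ defines a map from $\Xi$ to the resulting complex. The loose edges go to letters, the four new vertices go to the apices of the four blocks of $T$, and the remaining edges go to the corresponding edges of their cones. Attach the cone on $\Xi$ along this map. Its apex is denoted by $o_T$.
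\end{enumerate}
Every $2$-cell of $K$ is a triangle with three distinct vertices. Our group is $G=\pi_1(K)$. Since the cones are on connected graphs, $\pi_1(K_0)\to G$ is onto. Thus the preimage $\Gamma$ of $K_0$ in the universal cover of $K$ is a connected graph. The group $G$ acts freely on it, with two orbits of vertices and $n$ orbits of edges.

A \emph{copy of $\Pi$} is a labelling of $\Pi$ whose restrictions to $\Theta$ and to the seven blocks are selected.

\begin{lemma}\label{lem:lift}
The map to $K_0$ defined by a selected block, or by a copy of $\Pi$, lifts to $\Gamma$.
\end{lemma}

\begin{proof}
We show that the map extends to a map from a simply connected complex to $K$. For a block, use its cone. The union of $\Theta$ with the cones on $R_1,R_2,R_3,Q$ deformation retracts to $\Xi$, so it becomes contractible when the cone on $\Xi$ is added. Each cone on a $D_i$ is then attached along the path $p_{i+1}bp_{i+2}$, which preserves contractibility.
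\end{proof}

The next lemma will bound the longest edge of an equivariant map in terms of its energy. We list the labels of a block as $(s_1,\dots,s_6)$, with the first four edges forming a cycle.

\begin{lemma}\label{lem:sup}
With high probability the following holds. Let $\ell\colon[n]\to[0,\infty)$ satisfy $\frac1n\sum\ell(s)^2=1$, and suppose that $\ell(s_1)\le\ell(s_2)+\ell(s_3)+\ell(s_4)$ for every selected block. Then $\max\ell\le13$.
\end{lemma}

\begin{proof}
Below, $c_0>0$ is an absolute constant and $n$ is large. Let $S,S'\subseteq[n]$ with $|S|\ge n/2$ and $|S'|\ge\sqrt n$. The probability that no selected block has $s_1\in S'$ and $s_2,s_3,s_4\in S$ is at most $\exp(-c_0n^{3/2-\alpha})$. There are at most $4^n$ such pairs $(S,S')$. Next let $s\in[n]$ and $|S'|<\sqrt n$. The probability that no selected block has $s_1=s$ and $s_2,s_3,s_4\notin S'$ is at most $\exp(-c_0n^{1-\alpha})$. There are at most $(n+1)^{1+\sqrt n}$ such pairs $(s,S')$. So with high probability blocks of both kinds exist for all choices.

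Take $S=\{\ell\le\sqrt2\}$ and $S'=\{\ell>3\sqrt2\}$. We have $|S|\ge n/2$, so the first property gives $|S'|<\sqrt n$. The second then gives $\max\ell\le9\sqrt2<13$.
\end{proof}

\subsection{Counting copies}

A \emph{pattern} is a finite set $E$ with a set of ordered $6$-tuples and a set of ordered $27$-tuples, each tuple having distinct entries. For $F\subseteq E$, let $\beta(F)$ and $\tau(F)$ be the numbers of $6$-tuples and $27$-tuples with all their entries in $F$. Put
\[\dim F=|F|-(4+\alpha)\beta(F)-(8+\alpha)\tau(F).\]
After ordering the edges of the block and of $\Theta$, we regard labellings as tuples. A \emph{copy} of $F$ is an injection $F\to[n]$ that sends all tuples contained in $F$ to selected labellings. The edge set of $\Pi$ is a pattern, with seven $6$-tuples and one $27$-tuple, and its copies are the copies of $\Pi$ defined above.

\begin{lemma}\label{lem:sparse}
Fix $M$. With high probability, every $S\subseteq[n]$ with $|S|\le M$ satisfies
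\[|S|\ge(4+\alpha)\beta+(8+\alpha)\tau,\]
where $\beta$ and $\tau$ count the selected labellings of the block and of $\Theta$ with values in $S$.
\end{lemma}

\begin{proof}
There are finitely many patterns $E$ with $|E|\le M$, up to isomorphism. The expected number of copies of $E$ is at most $n^{\dim E}$, which tends to $0$ if $\dim E<0$.
\end{proof}

We say that two random variables are \emph{$\eps$-close} if their laws are within $\eps$ in total variation. The next lemma is a simple case of Spencer's results on counting extensions \cite{Spe}.

\begin{lemma}\label{lem:extension}
Let $A$ be a subset of a pattern $E$. Suppose that $\dim F>0$ whenever $\emptyset\ne F\subseteq A$, and that $\dim F>\dim A$ whenever $A\subsetneq F\subseteq E$. Fix $\eps>0$. With high probability, the number of copies of $A$ lies between $(1-\eps)n^{\dim A}$ and $(1+\eps)n^{\dim A}$, the pattern $E$ has copies, and the restriction to $A$ of a uniformly random copy of $E$ is $\eps$-close to a uniformly random copy of $A$.
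\end{lemma}

\begin{proof}
Fix an injection $\psi\colon A\to[n]$. Let $Y_\psi$ count the injective extensions $\phi\colon E\to[n]$ that send every tuple not contained in $A$ to a selected labelling. This variable is independent of the event that $\psi$ is a copy. Its mean $\mu=(1+o(1))n^{\dim E-\dim A}$ does not depend on $\psi$.

For two extensions $\phi,\phi'$, put $F=\phi^{-1}(\phi'(E))$. Any labelling required by both is the image under $\phi$ of a tuple contained in $F$ but not in $A$. If $F=A$, the two events are therefore independent. For a given $F\supsetneq A$ there are $O(n^{2|E|-|A|-|F|})$ pairs, and they contribute $O(\mu^2n^{\dim A-\dim F})$ to $\E\, Y_\psi^2$. So $Y_\psi$ has variance $o(\mu^2)$, and
\[\E\sum_{\psi\text{ a copy of }A}|Y_\psi-\mu|=o\big(\mu\,n^{\dim A}\big).\]
The same variance estimate for the pair $\emptyset\subseteq A$ gives the statement on the number of copies of $A$. The other two statements then follow from Markov's inequality.
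\end{proof}

Call a set of edges of $\Pi$ \emph{basic} if it is a single edge, or one of the seven blocks, or a pair of edges not contained in any of the seven blocks.

\begin{lemma}\label{lem:basic}
If $A$ is basic or empty, and $F\supsetneq A$ is a set of edges of $\Pi$, then $\dim F-\dim A\ge1-8\alpha$.
\end{lemma}

\begin{proof}
Let $\dim_0F=|F|-4\beta(F)-8\tau(F)$, so that $\dim_0-8\alpha\le\dim\le\dim_0$. We have $\dim_0F=|F|$ if $|F|\le2$, and $\dim_0F=2$ if $F$ is one of the seven blocks. It suffices to show that $\dim_0F\ge3$ in all other cases.

The edge set of $\Pi$ is the disjoint union of $R_1,R_2,R_3,Q$ and $D=D_1\cup D_2\cup D_3$. Consider a subset $F'$ of one of these five parts. If it contains none of the seven blocks, then $\dim_0F'=|F'|$. If it contains exactly one, then $\dim_0F'=2+(|F'|-6)$. If it contains two or three, then $F'\subseteq D$ and $\dim_0F'$ is at least $11-8=3$ or equal to $15-12=3$, respectively.

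If $F\not\supseteq\Theta$, then $\dim_0F$ is the sum of five such terms, and the claim follows. If $F\supseteq\Theta$, then $\dim_0F=8+\dim_0(F\cap D)-8$. The set $F\cap D$ contains the three loose edges, which do not lie in a single block, so $\dim_0(F\cap D)\ge3$.
\end{proof}

\begin{proposition}\label{prop:sampling}
Fix $N\ge1$ and $\eps>0$, and suppose that $\alpha<1/(8N)$. With high probability $\Pi$ has copies, and a uniformly random copy $\omega$ satisfies the following.
\begin{enumerate}
\item For each basic set $A$, the restriction $\omega|_A$ is $\eps$-close to a uniformly random copy of $A$.
\item For each edge $e$ of $\Pi$ there are jointly distributed random copies $\omega_1,\dots,\omega_N$ of $\Pi$, each $\eps$-close to $\omega$, with $\omega_1(e)=\dots=\omega_N(e)$. For every basic set $A$ with $e\notin A$, the tuple $(\omega_1|_A,\dots,\omega_N|_A)$ is $\eps$-close to a tuple of independent uniformly random copies of $A$.
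\end{enumerate}
\end{proposition}

\begin{proof}
Part (i) follows from Lemmas \ref{lem:extension} and \ref{lem:basic}.

For (ii), let $E$ be the pattern obtained from $N$ disjoint duplicates $\Pi_1,\dots,\Pi_N$ of the pattern $\Pi$ by identifying their elements $e$. Take a uniformly random copy of $E$, and let $\omega_j$ be its restriction to $\Pi_j$. For $F\subseteq E$, put $F_j=F\cap\Pi_j$. Then
\[\dim F=\sum_j\dim F_j\quad\text{if }e\notin F,\qquad\dim F=\sum_j\dim F_j-(N-1)\quad\text{if }e\in F.\]
If $F\supsetneq\Pi_j$, then Lemma \ref{lem:basic} for the basic set $\{e\}$ gives
\[\dim F-\dim\Pi_j=\sum_{i\ne j}(\dim F_i-1)>0.\]
So $\omega_j$ is close to $\omega$ by Lemma \ref{lem:extension}.

Let $A^*\subseteq E$ be the union of the $N$ disjoint duplicates of $A$, and let $F\supsetneq A^*$. If $e\notin F$, then $\dim F-\dim A^*\ge1-8\alpha$. If $e\in F$, then every $F_j$ strictly contains its duplicate of $A$, so
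\[\dim F-\dim A^*\ge N(1-8\alpha)-(N-1)=1-8N\alpha>0.\]
By Lemma \ref{lem:extension}, the tuple $(\omega_j|_A)_j$ is close to a uniformly random copy of $A^*$. The copies of $A^*$ form a subset of the $N$-tuples of copies of $A$. By the same lemma, both sets have $(1+o(1))n^{N\dim A}$ elements. This proves (ii).
\end{proof}

\subsection{Hyperbolicity}

A \emph{patch} is a finite collection of triangles, each identified with a $2$-cell of $K$, in which some of the sides are matched in pairs. Two matched sides must correspond to the same edge of $K$, and their triangles must correspond to different $2$-cells. The other sides are \emph{free}. The faces of a reduced van Kampen diagram or reduced spherical diagram over $K$ form a patch, because two adjacent faces mapping to the same $2$-cell would cancel.

\begin{lemma}\label{lem:patch}
Fix $M$. With high probability, every patch with $t\le M$ triangles and $B$ free sides satisfies $t\le33B/\alpha$.
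\end{lemma}

\begin{proof}
We assume the conclusion of Lemma \ref{lem:sparse} for sets of at most $33M$ labels.

The link of $o_T$ in $K$ is $\Xi$, which has girth $6$. The link of $o_\lambda$ is $K_{3,2+j}$, where $j$ is the number of complete frames having $\lambda$ as one of their four blocks. It has girth $4$. For a vertex $o$ of either kind, define
\[\nu(o)=\frac{\#\{\text{triangles of the patch containing }o\}}{\text{girth of the link of }o}+\#\{\text{free sides containing }o\}.\]
Follow the triangles containing $o$ across their matched sides at $o$. This produces closed and open non-backtracking walks in the link of $o$, and the open walks end at free sides. Between two visits to the same vertex, such a walk takes at least as many steps as the girth. Hence the walks together visit any given vertex of the link at most $\nu(o)$ times. Each visit uses at most two edges of the link, and these are different. We conclude:
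\begin{equation}\label{eq:mult}
\begin{gathered}
\text{each $2$-cell containing $o$ occurs at most $\nu(o)$ times in the patch;}\\
\text{each edge of $K$ at $o$ lies in at most $2\nu(o)$ triangles of the patch.}
\end{gathered}
\end{equation}

Write $\lambda\in T$ if $\lambda$ is one of the four blocks of $T$. In that case let $t_{T,\lambda}$ be the number of triangles of the patch containing the edge $o_To_\lambda$. Define weights
\[w(T)=\nu(o_T),\qquad w(\lambda)=\nu(o_\lambda)+\sum_{T\ni\lambda}\Big(w(T)-\tfrac12t_{T,\lambda}\Big).\]
By \eqref{eq:mult} we have $\frac12t_{T,\lambda}\le\min(\nu(o_T),\nu(o_\lambda))$. Therefore
\begin{equation}\label{eq:monotone}
w(\lambda)\ge\nu(o_\lambda),\qquad\text{and}\qquad w(\lambda)\ge w(T)\quad\text{if }\lambda\in T.
\end{equation}
Put $W_1=\sum_\lambda w(\lambda)$ and $W_2=\sum_Tw(T)$.

The cone of $\lambda$ has six $2$-cells containing a letter, and we give each of them weight $w(\lambda)$. The cone of $T$ has three such $2$-cells, and we give each weight $w(T)$. For $s\in[n]$, let $w_s$ be the largest weight of a $2$-cell containing the letter $s$, or $0$ if there is none. Let $\theta\ge0$. The set $\{s:w_s>\theta\}$ has at most $33M$ elements. By \eqref{eq:monotone}, it contains all the labels of every block and every frame of weight greater than $\theta$. Applying Lemma \ref{lem:sparse} to this set and integrating over $\theta$, we get
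\[\sum_sw_s\ge(4+\alpha)W_1+(8+\alpha)W_2.\]

Let $I$ be the number of matched pairs of sides that correspond to letters. For each letter, distinguish one $2$-cell of maximal weight containing it. In each of the $I$ pairs, at least one triangle corresponds to a $2$-cell that is not distinguished. Each triangle contains at most one letter. By \eqref{eq:mult} and \eqref{eq:monotone}, the number of occurrences of a $2$-cell is at most its weight. Hence
\begin{equation}\label{eq:I}
I\le6W_1+3W_2-\sum_sw_s\le2W_1-5W_2-\alpha(W_1+W_2).
\end{equation}

Write $t=t_1+t_2+t_3$, where $t_1$ counts the triangles from cones on blocks, $t_2$ counts the other triangles containing a letter, and $t_3=\sum t_{T,\lambda}$ counts the rest. Let $B_1\le B$ count the free sides containing some $o_\lambda$, and $B_2\le B$ those containing some $o_T$. Then
\[W_2=\frac{t_2+t_3}6+B_2,\qquad W_1=\frac{t_1+t_3}4+B_1+4W_2-\frac{t_3}2.\]
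Since $t_1+t_2\le2I+B$, this gives
\[2W_1-5W_2=\frac{t_1+t_2}2+2B_1+3B_2\le I+\frac{11}2B.\]
With \eqref{eq:I} we obtain $\alpha(W_1+W_2)\le\frac{11}2B$. Finally $W_1+W_2\ge t/6$ by \eqref{eq:monotone}.
\end{proof}

\begin{proposition}\label{prop:hyperbolic}
With high probability, $K$ is aspherical and $G$ is a non-elementary torsion-free hyperbolic group.
\end{proposition}

\begin{proof}
We use the following form of the separator theorem of Lipton and Tarjan \cite{LT}. For each $\eta>0$ there is $M$ such that, from any planar graph with $t$ vertices, one can delete at most $\eta t$ vertices and leave components with at most $M$ vertices. Take $\eta=\alpha/400$, and assume the conclusion of Lemma \ref{lem:patch} for this $M$.

Consider a reduced van Kampen diagram or reduced spherical diagram over $K$, with $t$ faces and $B$ free sides. Apply the separator theorem to its dual graph, and undo all matchings that involve a deleted face. This splits the diagram into patches with at most $M$ triangles each and at most $B+6\eta t$ free sides in total. Summing Lemma \ref{lem:patch} over them gives $t\le\frac{33}\alpha(B+6\eta t)$, and hence $t\le66B/\alpha$.

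For van Kampen diagrams this is a linear isoperimetric inequality, so $G$ is hyperbolic \cite[III.$\Gamma$.2.6]{BH}. For spherical diagrams $B=0$, so no reduced spherical diagram exists. A $2$-complex with this property is aspherical \cite{Ger}. It follows that $G$ is torsion-free.

The cone on a block adds $2$ to the Euler characteristic, and the cone on $\Xi$ adds $4$. With high probability there are more than $n$ selected blocks, so $\chi(K)>1$. Therefore $G$ is neither trivial nor infinite cyclic, and so it is non-elementary.
\end{proof}

\section{Proofs of the fixed point theorems}

For each $k\ge1$, put $N=2^k$, $\alpha=1/(16N)$ and $\eps=1/k$. Choose $n$ and an outcome of the random selection for which the conclusions of Lemma \ref{lem:sup} and Propositions \ref{prop:sampling} and \ref{prop:hyperbolic} hold. Let $G_k$ be the resulting group. Theorem \ref{thm:A} is contained in the following statement.

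\begin{theorem}\label{thm:main}
Each $G_k$ is a non-elementary torsion-free hyperbolic group with a finite two-dimensional classifying space. For every modulus $\delta$, the group $G_k$ has property F$\X_\delta$ for all sufficiently large $k$.
\end{theorem}

The first sentence is Proposition \ref{prop:hyperbolic}. For the second, suppose that for infinitely many $k$ the group $G_k$ acts isometrically without a fixed point on a space $X_k\in\X_\delta$. In \S\ref{sec:energy} and \S\ref{sec:limit}, limits are taken along these $k$, and we often omit $k$ from the notation.

\subsection{Almost minimising maps}\label{sec:energy}

Fix an even vertex $\gamma_0$ and an odd vertex $\gamma_1$ of $\Gamma$. An equivariant map $f$ from the vertices of $\Gamma$ to $X_k$ is the same thing as an arbitrary pair of points $f(\gamma_0),f(\gamma_1)$. These maps form a complete metric space for the supremum distance. Let $\ell_f(s)$ be the distance between the images of the endpoints of an edge with label $s$, and put
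\[\mathcal E(f)=\Big(\frac1n\sum_s\ell_f(s)^2\Big)^{1/2}.\]
This function is continuous and non-negative. By Ekeland's variational principle \cite{Eke}, there is an equivariant map $f$ such that
\begin{equation}\label{eq:ekeland}
\mathcal E(f')\ge\mathcal E(f)-\tfrac1k\,d(f,f')\qquad\text{for all equivariant }f'.
\end{equation}
Since $\Gamma$ is connected and there is no fixed point, $\mathcal E(f)>0$. We rescale $X_k$ so that $\mathcal E(f)=1$, which preserves \eqref{eq:ekeland}. Selected blocks lift to $\Gamma$, so the triangle inequality and Lemma \ref{lem:sup} give $\ell_f\le13$. Put $\rho=13\cdot39$.

A copy $\omega$ of $\Pi$ lifts to $\Gamma$ by Lemma \ref{lem:lift}. Composing with $f$ gives a configuration in $X_k$ of diameter at most $\rho$, defined up to the action of $G_k$. Let $\mathcal M$ be the countable set of midpoint expressions in the vertices of $\Pi$. For $U,V\in\mathcal M$, let $d_\omega(U,V)$ be the distance between their values in this configuration. Since balls are convex, $d_\omega(U,V)\le\rho$. From now on $\omega$ is uniformly random.

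\begin{definition}
A pair $(U,V)\in\mathcal M^2$ is \emph{separated} if there are an edge $e=yy'$ of $\Pi$ and basic sets $A,A'$, neither containing $e$, with the following property. Every vertex occurring in $U$ is joined to $y$ by a path in $A$, and every vertex occurring in $V$ is joined to $y'$ by a path in $A'$. Paths of length zero are allowed.
\end{definition}

\begin{lemma}\label{lem:separated}
If $(U,V)$ is separated, then $\liminf_k\E\, d_\omega(U,V)^2\ge1$.
\end{lemma}

\begin{proof}
By symmetry we may assume that $y$ is even. The edges of $A$ that can be reached from $y$ within $A$ form a tree or a block. So a copy $\psi$ of $A$ determines a lift of this subgraph to $\Gamma$ sending $y$ to $\gamma_0$. Composing with $f$ and evaluating $U$, we get a point $U(\psi)$ within $\rho$ of $f(\gamma_0)$. In the same way, a copy $\psi'$ of $A'$ gives a point $V(\psi')$ within $\rho$ of $f(\gamma_1)$, using the lift that sends $y'$ to $\gamma_1$.

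Let $g_s\in G_k$ be such that the edge at $\gamma_0$ with label $s$ ends at $g_s\gamma_1$. Then every copy $\omega$ of $\Pi$ satisfies
\[d_\omega(U,V)=d\big(U(\omega|_A),\,g_{\omega(e)}V(\omega|_{A'})\big).\]
Take $\omega_1,\dots,\omega_N$ as in Proposition \ref{prop:sampling}(ii), and let $s$ be their common label on $e$. This label is $\frac2k$-close to a uniform element of $[n]$. Put
\[\bar U=M_k\big(U(\omega_1|_A),\dots,U(\omega_N|_A)\big),\qquad\bar V=M_k\big(V(\omega_1|_{A'}),\dots,V(\omega_N|_{A'})\big).\]
Each of the two lists of arguments is $\frac1k$-close to a list of independent identically distributed points. By Lemma \ref{lem:LLN} there are deterministic points $y_0,y_1$, with $d(y_i,f(\gamma_i))\le\rho$, such that
\[\E\, d(\bar U,y_0)^2=o(1)\qquad\text{and}\qquad\E\, d(\bar V,y_1)^2=o(1).\]
Let $f'$ be the equivariant map with $f'(\gamma_i)=y_i$. All the distances below are bounded independently of $k$. Isometries commute with $M_k$, so \eqref{eq:W} gives
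\begin{align*}
\mathcal E(f')^2&=\E\, d(y_0,g_sy_1)^2+o(1)=\E\, d(\bar U,g_s\bar V)^2+o(1)\\
&\le\frac1N\sum_{j=1}^N\E\, d_{\omega_j}(U,V)^2+o(1)=\E\, d_\omega(U,V)^2+o(1).
\end{align*}
On the other hand, $\mathcal E(f')\ge1-\rho/k$ by \eqref{eq:ekeland}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:limit}

The function $d_\omega$ is a random element of the compact metrisable space $[0,\rho]^{\mathcal M\times\mathcal M}$. Along a subsequence it converges in law to a random element $d_\infty$. Every point in the support of the law of $d_\infty$ is a pointwise limit of functions $d_{\omega_k}$, for suitable copies $\omega_k$. It is therefore the distance function on $\mathcal M$ of a configuration in an ultralimit of the $X_k$, which is a uniformly convex Busemann space. Tightness and widths depend only on this distance function. So we may treat $d_\infty$ as a random configuration and apply the results of \S\ref{sec:rigid} to it. We write $|e|$ for the length of an edge $e$ in this configuration.

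Proposition \ref{prop:sampling}(i) and Lemma \ref{lem:separated} give three facts.
\begin{itemize}
\item[(a)] $\E\,|e|^2=1$ for every edge $e$ of $\Pi$.
\item[(b)] The widths of the seven blocks have the same law.
\item[(c)] $\E\, d_\infty(U,V)^2\ge1$ for every separated pair $(U,V)$.
\end{itemize}
We use (a) and (c) through the following consequence.
\begin{itemize}
\item[(d)] Let $(U,V)$ be separated, and let $e_1,e_2$ be edges, possibly equal. If almost surely $d_\infty(U,V)\le\frac12(|e_1|+|e_2|)$, then almost surely $d_\infty(U,V)=|e_1|=|e_2|$.
\end{itemize}
Indeed, equality must hold throughout the chain
\[1\le\E\, d_\infty(U,V)^2\le\E\Big(\frac{|e_1|+|e_2|}2\Big)^2\le\E\,\frac{|e_1|^2+|e_2|^2}2=1.\]

We claim that $d_\infty$ is almost surely tight. The table lists, for each condition, a separated pair together with its edge $e$ and basic sets $A,A'$.
\[
\begin{array}{c|c|c|c|c|c}
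&U&V&e&A&A'\\\hline
\text{(T1)}&m(y,w')&m(w,y')&yw&\{yw'\}&\{wy'\}\\
\text{(T2)}&m(p_i,x)&m(b,u_j)&p_ib&R_i&\{bp_j,\ p_ju_j\}\\
\text{(T3)}&m(p_i,c_i)&m(b,a_i)&p_ib&R_i&D_i\\
\text{(T4)}&W(b,p_2,p_3)&W(p_1,z_3,z_2)&bp_1&D_1&\{p_1z_3,\ p_1z_2\}
\end{array}
\]
In the first two rows, \eqref{B} bounds $d_\infty(U,V)$ by $\frac12(|yw|+|w'y'|)$ and by $\frac12(|p_ib|+|xu_j|)$ respectively. So (d) gives (T1) and (T2).

Lemma \ref{lem:first} now applies, and it gives $d_\infty(c_i,a_i)\le L=|p_ib|$. In the third row we therefore have
\[d_\infty(U,V)\le\tfrac12\big(|p_ib|+d_\infty(c_i,a_i)\big)\le|p_ib|.\]
By (d), both inequalities are equalities, which is (T3).

The edges $bp_1$, $p_2z_3$ and $p_3z_2$ all have length $L$. In the fourth row, \eqref{eq:W} thus gives $d_\infty(U,V)\le|bp_1|$, and (d) gives equality. There are only countably many expressions $W$, so (T4) holds almost surely. This proves the claim.

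By Proposition \ref{prop:rigid}, almost surely $r(D_i)\le r(Q)$ for each $i$. By (b) these bounded random variables have the same mean, so they are almost surely equal. The second part of Proposition \ref{prop:rigid} then gives $r(Q)=0$ and $r(R_1)=2L$ almost surely. Using (b) once more, we get $L=0$ almost surely. This contradicts (a), and Theorem \ref{thm:main} is proved.\qed

\subsection{Proofs of Theorem \ref{thm:B} and of the corollaries}\label{sec:consequences}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Non-elementary hyperbolic groups are acylindrically hyperbolic. Minasyan and Osin \cite{MO} proved that every countable family of countable acylindrically hyperbolic groups has a common quotient that is finitely generated and acylindrically hyperbolic, and in particular infinite. Let $G$ be such a quotient of the groups $G_k$.

Suppose that $G$ acts isometrically on a uniformly convex Busemann space with modulus $\delta$. By Theorem \ref{thm:main}, some $G_k$ has property F$\X_\delta$. It acts through $G$, so $G$ has a fixed point.

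Finally, every countable group embeds in a quotient of any given acylindrically hyperbolic group \cite{DGO,Osi}, and quotients of $G$ inherit its fixed point property.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:classes}]
By Theorem \ref{thm:A}, it is enough to find a modulus common to all members of $\X$. Suppose that no $\delta_\eps$ works for some $\eps>0$. After rescaling members of $\X$, we find triples $x_j,y_j,z_j$ with
\[\max\big(d(z_j,x_j),d(z_j,y_j)\big)=1,\qquad d(x_j,y_j)\ge\eps,\qquad d\big(z_j,m(x_j,y_j)\big)\to1.\]
The ultraproduct based at $(z_j)$ belongs to $\X$ but is not uniformly convex, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:affine}]
Let $G$ act on $X\in\X_\delta$ by $C$-Lipschitz maps that preserve midpoints. The metric $d'(x,y)=\sup_gd(gx,gy)$ is $G$-invariant, and $d\le d'\le Cd$, so it is complete. The point $m(x,y)$ is a $d'$-midpoint, and \eqref{B} passes to the supremum. Since $d(gx,gy)\ge d'(x,y)/C$ for every $g$, condition \eqref{UC} holds for $d'$ with modulus $\eps\mapsto\delta_{\eps/C}$. Now apply Theorem \ref{thm:B} to $(X,d')$.
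\end{proof}

\section{Further remarks and questions}\label{sec:questions}

\noindent{\bf The Busemann condition.}
The spaces in \cite{TW} are only required to satisfy \eqref{UC}, and our results do not reach that generality. We use \eqref{B} to know that averaging does not increase the energy, and again to obtain flat pieces from the cases of equality. We have no substitute for either step.

\begin{que}
Is there an infinite finitely generated group with the fixed point property for all complete geodesic spaces satisfying \eqref{UC}?
\end{que}

\noindent{\bf Expanders.}
The proof uses no Poincar\'e inequality on a family of finite graphs, and it does not produce one. We do not know whether the groups $G_k$ have finite quotients of unbounded order. In particular, the following question of Eskenazis, Mendel and Naor \cite{EMN} is not settled here.

\begin{que}
Is there a metric space of bounded geometry that embeds coarsely in no complete CAT(0) space?
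\end{que}

\noindent{\bf Bounded products.}
Tessera and Winkel \cite{TW} show that the bounded product of finite quotients of a Kazhdan group has coarse property FH. The key point is that the spectral gap of a direct power does not depend on the number of factors. The total variation estimates of Proposition \ref{prop:sampling} do deteriorate under direct powers.

\begin{que}
Let $G$ have property F$\X_\delta$ and a finite generating set $S$. Does the bounded product of infinitely many copies of $(G,S)$ have coarse property F$\X_\delta$?
\end{que}

\end{document}
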